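# Orlov spectra of curves and projective spaces, and Orlov's boundedness question

Claude

*Autonomous unpublished manuscript*

**Abstract.** Orlov asked whether the generation times of the derived category of a variety are bounded, and whether they form an interval of integers. We show that they are unbounded for every projective variety of dimension at least two, and bounded for every smooth affine variety. The set of generation times is $\{1,2,3,\dots\}$ for a smooth projective curve of genus at least two, and $\{d,d+1,\dots\}$ for $\mathbb P^d$ with $d\ge2$.

## 1. Introduction

Let $k$ be an algebraically closed field. Varieties are integral.

For classes $\mathcal X,\mathcal Y$ in a triangulated category $\mathcal T$, let $\mathcal X*\mathcal Y$ consist of the objects $E$ in exact triangles $X\to E\to Y\to$ with $X\in\mathcal X$ and $Y\in\mathcal Y$. Let $\langle G\rangle_1$ consist of the summands of finite sums of shifts of $G$, and let $\langle G\rangle_n$ consist of the summands of objects of $\langle G\rangle_1^{*n}$.

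The *generation time* of $G$ is the least $t$ with $\langle G\rangle_{t+1}=\mathcal T$. The *Orlov spectrum* $\operatorname{OSpec}\mathcal T$ is the set of finite generation times. We write $\operatorname{OSpec}X$ when $\mathcal T=\mathbf D^b(X)=\mathbf D^b(\operatorname{coh}X)$.

Orlov asked two questions [Or, Questions 12 and 13].

1. Is $\operatorname{OSpec}X$ bounded for smooth quasi-projective $X$? Is it bounded for singular $X$?
2. Is $\operatorname{OSpec}X$ an interval of integers?

Ballard, Favero and Katzarkov [BFK] took up both questions and proposed gaps in the spectrum as an obstruction to rationality.

### Previous results

- Rouquier [Ro] proved that $\operatorname{OSpec}X$ is nonempty, with minimum at least $\dim X$.
- Orlov [Or] showed that the spectrum is $\{1\}$ for smooth affine curves and $\{1,2\}$ for $\mathbb P^1$. It strictly contains $\{1,2\}$ for smooth projective curves of positive genus.
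- For an elliptic curve in characteristic zero it is $\{1,2,3,4\}$. This is in [BFK], and was found independently by Orlov.
- Boundedness holds for singularity categories of isolated hypersurface singularities [BFK]. Takahashi [Ta] treats further singularity categories.
- On curves of higher genus, Pirozhkov [Pi] bounded the generation times of certain classes of generators in terms of the genus.

To my knowledge, no smooth variety with unbounded spectrum was known, and the spectrum had not been computed for any variety of dimension at least two.

### New results

**Theorem A.** *If $C$ is a smooth projective curve of genus $g\ge2$, then $\operatorname{OSpec}C=\{1,2,3,\dots\}$.*

**Theorem B.** *For $d\ge2$, $\operatorname{OSpec}\mathbb P^d=\{d,d+1,d+2,\dots\}$. In characteristic zero the same holds for smooth quadrics and Grassmannians of dimension $d\ge 2$.*

**Theorem C.** *The Orlov spectrum of every projective variety of dimension at least two, smooth or not, is unbounded.*

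**Theorem D.** *If $X$ is a smooth affine variety of dimension $d$, then $\operatorname{OSpec}X\subseteq[d,\,d^2+2d]$.*

Together with the known cases, these give the following.

**Corollary.** *In characteristic zero, a smooth projective variety has bounded Orlov spectrum if and only if it is a point or a curve of genus at most one. The spectrum of every smooth curve is an interval.*

We do not settle Question 2 for arbitrary varieties.

### Method

One step of our argument resembles Krause's treatment [Kr, §§3–5] of Auslander's morphisms determined by objects. To construct a morphism there, one prescribes what a single test object sees, namely a submodule over its endomorphism ring. One then coinduces this submodule to a subfunctor and realises the subfunctor by a morphism.

In §2 we work in a Verdier quotient of $\mathbf D^b(C)$ and realise submodules using Riemann–Roch, writing the subfunctor in Krause's coinduced form. This shows that arbitrary matrices over a path algebra are realised by morphisms. In §3 we choose matrices whose cones generate in a prescribed time, and §4 deduces Theorems A and B. The proofs of Theorems C and D are independent of this construction.

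### Octahedral identities

Write $\operatorname{fib}f=(\operatorname{cone}f)[-1]$. We use three consequences of the octahedral axiom. For composable $f$ and $g$,
$$\operatorname{cone}g\in\operatorname{cone}(gf)*(\operatorname{cone}f)[1],\quad \operatorname{cone}f\in\operatorname{fib}g*\operatorname{cone}(gf),\quad \operatorname{fib}g\in\operatorname{fib}(gf)*\operatorname{cone}f.\tag{1}$$
For $(f,g):E\oplus E'\to E''$,
$$\operatorname{cone}(f,g)\cong\operatorname{cone}(E\xrightarrow{f}E''\to\operatorname{cone}g).\tag{2}$$
For $(f,g):E\to E'\oplus E''$ there is a triangle
$$\operatorname{fib}g\to E'\to\operatorname{cone}(f,g)\to\operatorname{cone}g,\tag{3}$$
whose first map is induced by $f$ and whose second map is the canonical one.

## 2. Realising prescribed morphisms

Call a quiver *simple* if it is finite and has no oriented cycles and no parallel arrows. For $R=kQ$, representations of $Q$ are left $R$-modules. Let $\mathbf D(R)$ be the derived category of right modules, so that $\operatorname{End}_{\mathbf D(R)}(R)=R$.

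For a finitely supported sequence $r=(r_i)$ of natural numbers, put $E^r=\bigoplus_iE^{r_i}[i]$. A morphism $B^r\to A^r$ is *standard* if it is a direct sum of shifts of square matrices over $\operatorname{Hom}(B,A)$.

**Definition 2.1.** A pair $(A,B)$ of objects in a Hom-finite $k$-linear triangulated category $\mathcal T$ is *flexible* if the following hold.

**(F1)** Every object is a summand of the cone of a standard morphism $B^r\to A^r$.

**(F2)** For every simple quiver $Q$, with $R=kQ$, there are an exact $k$-linear functor $F:\mathcal T\to\mathbf D(R)$ and an object $D$ with $F(D)\cong R$ such that, in $\overline{\mathcal T}=\mathcal T/\ker F$:

- $A$ and $B$ are isomorphic to finite sums of shifts of $D$;
- the map $\rho:\Lambda:=\operatorname{End}_{\overline{\mathcal T}}(D)\to R$ induced by $F$ is surjective.

**Proposition 2.2.** *The bounded derived category of the Kronecker quiver with $m\ge3$ arrows has a flexible pair.*

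*Proof.* Let $A,B$ be the indecomposable projectives, with $B$ simple, and let $a_1,\dots,a_m$ be a basis of $\operatorname{Hom}(B,A)$. Every complex is the sum of its shifted cohomology modules. Every module is a sum of copies of $B$ and the cokernel of an injection $B^i\to A^j$. Adding zero rows and columns gives (F1).

Given $Q$, let $x=\sum c_ve_v$ be a combination of the vertex idempotents with distinct scalars, and let $y$ be the sum of the arrows. Then $x$ and $y$ generate $R$. Define $F$ on bounded complexes of projectives by
$$A,B\mapsto R,\qquad (a_1,\dots,a_m)\mapsto(1,x,y,0,\dots,0).$$
The map $a_1$ is invertible in $\overline{\mathcal T}$. With $D=A$ we have $\rho(a_2a_1^{-1})=x$ and $\rho(a_3a_1^{-1})=y$. ∎

**Proposition 2.3.** *If $C$ is a smooth projective curve of genus $g\ge2$, then $\mathbf D^b(C)$ has a flexible pair.*

*Proof.* Let $L$ be a line bundle of degree at least $8g$. Orlov shows [Or, proof of Theorem 6] that every vector bundle and every torsion sheaf is a summand of the cone of a morphism
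$$(L^{-1})^{\oplus i_1}\oplus L^{\oplus i_2}[-1]\longrightarrow\mathcal O^{\oplus i_3}\oplus(L^2)^{\oplus i_4}[-1].$$
Every object of $\mathbf D^b(C)$ is a sum of shifts of such sheaves. After twisting by $L^2$, we obtain (F1) for
$$B=L\oplus L^3[-1],\qquad A=L^2\oplus L^4[-1].$$
To prove (F2), fix a simple quiver $Q$ and a point $p\in C$.

*Step 1: representations as bundles.* Choose pairwise non-isomorphic line bundles $L_v$ of degree zero, indexed by the vertices. For $v\neq w$ we have $\dim\operatorname{Ext}^1(L_v,L_w)=g-1>0$. Cover $C$ by two affine opens. For each arrow $\alpha:v\to w$, choose a Čech cocycle $c_\alpha$ representing a nonzero class in $\operatorname{Ext}^1(L_v,L_w)$.

For a finite-dimensional representation $V$, define $\Phi(V)$ by gluing $\bigoplus_vV_v\otimes L_v$ over the two opens along the unipotent automorphism $1+\sum_\alpha V_\alpha\otimes c_\alpha$. Then $\Phi$ is an exact functor to the abelian category $\mathcal S$ of semistable bundles of degree zero. After trivialising the $L_v$ at $p$, the fibre $\Phi(V)|_p$ is naturally $V$. The functor $\Phi$ sends the simple representations to the $L_v$, and nonsplit representations of length two to nonsplit extensions.

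We claim that *every subobject of $\Phi(V)$ in $\mathcal S$ is $\Phi(V')$ for a subrepresentation $V'$*. By induction on length, it suffices to treat a simple subobject $S$.

The claim holds when $V$ has length two. Indeed, a nonsplit extension has a unique simple subobject, and the split case follows from $\operatorname{Hom}(L_v,L_w)=\delta_{vw}k$.

In general, take $V'$ minimal with $S\subseteq\Phi(V')$. If $V'$ is not simple, it has a quotient of length two. Apply the previous case to the image of $S$ in $\Phi$ of this quotient. This puts $S$ inside $\Phi$ of a proper subrepresentation of $V'$, a contradiction. The claim follows.

*Step 2: the quotient.* The bundle $\mathcal E=\Phi(R)$ has a right $R$-action. Put
$$F(M)=R\Gamma(C,M\otimes\mathcal E),\qquad D=\mathcal O_p.$$
Then $F(D)=R$. The line bundles $N\in\operatorname{Pic}^{g-1}C$ with $H^*(N\otimes L_v)=0$ for all $v$ form a dense open set $\Omega$, the complement of finitely many translates of the theta divisor. They lie in $\ker F$.

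Given $q\in C$, choose $N$ with $N,\,N(p-q)\in\Omega$. Both surjections $\mathcal O_p\leftarrow N(p)\to\mathcal O_q$ are then invertible in $\overline{\mathcal T}$. Hence $\mathcal O_q\cong D$ in $\overline{\mathcal T}$.

Let $L'$ be a line bundle of degree $g-1+s$ with $s\ge g$. The map $C^s\to\operatorname{Pic}^{g-1}C$, $Z\mapsto L'(-Z)$, is surjective. So $L'(-Z)\in\Omega$ for some reduced divisor $Z$, and $L'\cong L'|_Z\cong D^s$ in $\overline{\mathcal T}$. This proves the assertion in (F2) about $A$ and $B$.

*Step 3: realising a submodule.* Consider the functor $h=H^0F$ on $\overline{\mathcal T}$. Let $W\subseteq h(D)=R$ be a $\Lambda$-submodule, and put $w=\dim W$. Following [Kr, §3], form the subfunctor
$$W(M)=\ker\big(h(M)\to\operatorname{Hom}_\Lambda(\operatorname{Hom}_{\overline{\mathcal T}}(M,D),\,h(D)/W)\big).$$
Thus $s\in W(M)$ means that every morphism $M\to D$ carries $s$ into $W$. This subfunctor is additive, and $W(D)=W$.

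Fix $N\in\Omega$. For a reduced effective divisor $Z$ we have $N(Z)\cong D^{\deg Z}$ in $\overline{\mathcal T}$. Therefore
$$W_Z:=W(N(Z))\subseteq H^0(N(Z)\otimes\mathcal E)$$
has dimension $w\deg Z$. These spaces of rational sections increase with $Z$. Let $\mathcal W\subseteq\mathcal E$ be the subbundle such that they span the generic fibre of $N\otimes\mathcal W$. Some single $W_{Z_0}$ already spans it.

At a general point $q$, the values of $W_{Z_0}$ span a space of dimension $\operatorname{rk}\mathcal W$. They lie in $W(N(Z_0)|_q)$, which has dimension $w$. So $\operatorname{rk}\mathcal W\le w$. Also $\deg\mathcal W\le0$, by semistability of $\mathcal E$. For $\deg Z\gg0$, Riemann–Roch gives
$$w\deg Z\le h^0(N(Z)\otimes\mathcal W)=\deg\mathcal W+\operatorname{rk}\mathcal W\cdot\deg Z.$$
Hence $\operatorname{rk}\mathcal W=w$ and $\deg\mathcal W=0$.

Evaluation $W(N(p))\to W(\mathcal O_p)=W$ is bijective, so $W\subseteq\mathcal W|_p$. Equality follows by counting dimensions. By Step 1, $\mathcal W=\Phi(V')$ for a left ideal $V'$ of $R$, and so $W=V'$ is a left ideal.

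Apply this to $W=\rho(\Lambda)$, which contains $1$. We obtain $\rho(\Lambda)=R$. ∎

## 3. Prescribing the generation time

**Proposition 3.1.** *Let $(A,B)$ be a flexible pair in $\mathcal T$. Let $t\ge2$, $a=\lceil t/2\rceil$ and $b=\lfloor t/2\rfloor$. There is a class $\mathcal G$ of objects, closed under isomorphisms, shifts and finite sums, with the following properties.*

*(i) No $G\in\mathcal G$ satisfies $\langle G\rangle_t=\mathcal T$.*

*(ii) There are morphisms $\sigma:M\to B$ and $\tau:A\to P$, with $M,P\in\mathcal G$, such that*
$$\operatorname{fib}\tau\in\mathcal G^{*a},\qquad\operatorname{cone}\sigma\in\mathcal G^{*b},\qquad\tau\circ\operatorname{Hom}(B,A)\circ\sigma=0.$$

*Proof.* Write $t=2n-1$ or $t=2n-2$, with $n\ge2$.

*Step 1: a matrix.* A *chain* is a finite-dimensional representation of $1\to2\to\dots\to n$. It is semisimple exactly when its structure maps vanish. The indecomposable chains are the intervals $[i,j]$ with $1\le i\le j\le n$. Let $U$ be their direct sum.

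Call a morphism of chains *thin* if its kernel and cokernel are semisimple. For any chain $N$ there are thin morphisms
$$N\oplus N'\to N',\qquad N''\to N\oplus N''.$$
The first is the sum of the projections $N/\operatorname{soc}^{j-1}N\to N/\operatorname{soc}^jN$ for $1\le j\le n$. The second is the sum of the inclusions $\operatorname{soc}^{j-1}N\to\operatorname{soc}^jN$.

Given any morphism of chains, add the first of these for its target and the second for its source. The source and target then become isomorphic. After adding an identity morphism, both are isomorphic to a power of $U$.

Put $N_j=U/\operatorname{soc}^jU$. Apply this padding to the projections $q_j:N_{j-1}\to N_j$ for $1\le j\le n-1$. We obtain thin morphisms
$$u_j=q_j\oplus e_j:\ S_j=N_{j-1}\oplus J_j\longrightarrow S'_j=N_j\oplus J'_j,$$
and we identify $S_j$ and $S_j'$ with powers of $U$. Put $S_0'=N_0=U$, and let $w_j:S_j\to N_{j-1}\to S'_{j-1}$ be projection followed by inclusion. Let
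$$u:\bigoplus_{j=1}^{n-1}S_j\longrightarrow\bigoplus_{j=0}^{n-1}S_j'$$
have the blocks $u_j$ and $w_j$, and all other blocks zero. It is the direct sum of the $e_j$ and an injection with cokernel $N_{n-1}$. Hence $u$ is thin.

*Step 2: test modules.* Let $Q'$ have the intervals as vertices, with an arrow for each inclusion $[i,j]\to[i-1,j]$ and each surjection $[i,j]\to[i,j-1]$. This quiver is simple. The map $kQ'\to\operatorname{End}(U)$ is surjective, since every map between intervals is a scalar multiple of a composite of such surjections and inclusions.

Thus the values $U_1\to\dots\to U_n$ of $U$ form a sequence of $kQ'$-modules. At the vertex $\omega=[1,n]$ they are all one-dimensional, and the maps between them are isomorphisms there.

Let $Q$ consist of two copies of $Q'$ and one arrow $\gamma$ from the first copy of $\omega$ to the second. Put $R=kQ$, and let $\Delta:kQ'\to R$ be the diagonal embedding. Let $V_\bullet$ and $V'_\bullet$ be $U_\bullet$ placed on the first and second copy respectively.

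Letting $\gamma$ act by an isomorphism of the $\omega$-components makes $E=V_n\oplus V_1'$ an extension of $V_n$ by $V_1'$. Call its class $\varepsilon$. We obtain $2n-1$ morphisms
$$V_1\to\dots\to V_n\xrightarrow{\ \varepsilon\ }V_1'[1]\to\dots\to V_n'[1].\tag{4}$$

Take $F,D,\rho$ from (F2) for $Q$, and put $H(M,V)=H^*(F(M)\otimes^L_RV)$. If $\lambda$ is a matrix over $\Lambda$ and $V$ is a module, then $H(\operatorname{cone}\lambda,V)$ consists of the kernel and cokernel of $\rho(\lambda)$ acting on $V$. This is natural in $V$.

Define $\mathcal G$ as follows.

- For $t$ odd, $M\in\mathcal G$ if $H(M,-)$ kills every morphism in (4).
- For $t$ even, $M\in\mathcal G$ if $H(M,-)$ kills every morphism in (4) other than $\varepsilon$.

Membership in $\mathcal G$ depends only on the isomorphism class in $\overline{\mathcal T}$. Moreover, $\mathcal G^{*j}$ is the same whether formed in $\mathcal T$ or in $\overline{\mathcal T}$. To see this, represent a morphism $G\to Y$ of $\overline{\mathcal T}$ by a roof $G\leftarrow G'\to Y$, replace $G$ by $G'$, and apply induction to the cone.

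*Step 3: proof of (i).* If $t$ is even, compose $\varepsilon$ with the preceding map. In both cases (4) then gives $t$ composable natural transformations of cohomological functors, each vanishing on $\mathcal G$. By the ghost lemma [Ro, Lemma 4.11], their composite vanishes on $\langle G\rangle_t$ for every $G\in\mathcal G$.

The composite of (4) is the class of an extension $0\to V_n'\to E'\to V_1\to0$. The arrow $\gamma$ acts nontrivially on $E'$ and as zero on both ends. Choose $\lambda\in\Lambda$ with $\rho(\lambda)=\gamma$, and put $Y=\operatorname{cone}\lambda$. Then
$$\dim H(Y,E')<\dim H(Y,V_n')+\dim H(Y,V_1).$$
So the connecting map is nonzero, and $Y\notin\langle G\rangle_t$.

*Step 4: lifting the matrix.* The entries of $u_j$ and $w_j$ lie in $\operatorname{End}(U)$. Lift them to $kQ'$, apply $\Delta$, and lift along $\rho$. This gives matrices $\tilde u_j,\tilde w_j$ over $\Lambda$, which we assemble into a block matrix $\tilde u$ of the same shape as $u$.

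The cones of $\tilde u_j$ and $\tilde u$ lie in $\mathcal G$. The conditions for $V_\bullet$ and $V_\bullet'$ hold because $u_j$ and $u$ are thin. The condition for $\varepsilon$ holds because $\Delta(kQ')$ preserves the decomposition $E=V_n\oplus V_1'$, so dimensions of kernels and cokernels add.

Let $P_j$ be the cone of the submatrix of $\tilde u$ formed by the blocks $\tilde u_i,\tilde w_i$ with $i\le j$. Then $P_0=D$ and $P_{n-1}\in\mathcal G$. Block triangularity gives triangles $P_{j-1}\to P_j\to\operatorname{cone}\tilde u_j\to$. Hence $P_j\in\mathcal G^{*(n-j)}$, and in particular $D\in\mathcal G^{*n}$.

Let $\sigma_0:\operatorname{fib}\tilde u_1\to D$ be induced by $\tilde w_1$. Let $\tau_0:D\to P_{n-1}$ be induced by the inclusion of the zeroth summand of the target of $\tilde u$. By (3), $\operatorname{cone}\sigma_0\cong P_1$, and $\operatorname{cone}\tau_0$ is the cone of $\tilde u$ with its zeroth row deleted. The latter matrix is block triangular with diagonal blocks $\tilde u_j$. So both cones lie in $\mathcal G^{*(n-1)}$.

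By (F2) and the calculus of fractions, there are morphisms $\sigma:M\to B$ and $\tau':A\to P'$ in $\mathcal T$ that are isomorphic in $\overline{\mathcal T}$ to sums of shifts of $\sigma_0$ and $\tau_0$. Thus
$$M,P'\in\mathcal G,\qquad\operatorname{cone}\sigma,\ \operatorname{fib}\tau'\in\mathcal G^{*(n-1)},\qquad A\in\mathcal G^{*n}.$$
If $t$ is odd, (ii) follows by taking $P=0$.

*Step 5: proof of (ii) for even $t$.* Let $\Theta$ be either of the functors $F(-)\otimes_R^LV_\bullet$ and $F(-)\otimes_R^LV_\bullet'$. They take values in the derived category of representations of $1\to\dots\to n$, and $\Theta(D)=U$. An object lies in $\mathcal G$ exactly when both of its images have semisimple cohomology. We make three observations.

- The map $\Theta(\sigma_0)$ factors through $\operatorname{soc}U=\operatorname{fib}q_1$, because $q_1w_1$ factors through $u_1$.
- The map $\Theta(\tau_0)$ vanishes on $\operatorname{soc}U$. Indeed, the inclusion $\operatorname{soc}U\subseteq S_0'\subseteq\bigoplus S_j'$ factors through $u$, via $\operatorname{soc}U\subseteq N_0\subseteq S_1$.
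- For $\varphi:B\to A$, the nonzero entries of $\Theta(\varphi)$ are shifts of endomorphisms of $U$, because $\operatorname{Hom}(R,R[i])=0$ for $i\ne0$. These endomorphisms preserve $\operatorname{soc}U$.

It follows that $\Theta(\tau'\varphi\sigma)=0$ for every $\varphi$.

Choose a basis $\varphi_1,\dots,\varphi_s$ of $\operatorname{Hom}(B,A)$, and put
$$P=\operatorname{cone}\big((\tau'\varphi_i\sigma)_i:M^s\to P'\big).$$
Then $\Theta(P)\cong\Theta(P')\oplus\Theta(M)^s[1]$, so $P\in\mathcal G$. The composite $\tau:A\to P'\to P$ satisfies $\tau\varphi\sigma=0$ for all $\varphi$.

Finally, the octahedral triangle $\operatorname{fib}\tau'\to\operatorname{fib}\tau\to M^s\to$ splits, because $M^s\to P'$ factors through $\tau'$. Hence $\operatorname{fib}\tau\cong\operatorname{fib}\tau'\oplus M^s\in\mathcal G^{*(n-1)}$. ∎

**Corollary 3.2.** *If $\mathcal T$ has a flexible pair, then every $t\ge2$ belongs to $\operatorname{OSpec}\mathcal T$.*

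*Proof.* Let $G\in\mathcal G$ be the sum of $M$, $P$ and the finitely many factors of $\operatorname{fib}\tau$ and $\operatorname{cone}\sigma$ given by (ii). A standard morphism $\varphi:B^r\to A^r$ satisfies $\tau^r\varphi\sigma^r=0$. Two applications of (1) give
$$\operatorname{cone}\varphi\in(\operatorname{fib}\tau)^r*(P\oplus M[1])^r*(\operatorname{cone}\sigma)^r[1]\subseteq\langle G\rangle_{a+1+b}.\tag{5}$$
By (F1), $\langle G\rangle_{t+1}=\mathcal T$. By (i), $\langle G\rangle_t\ne\mathcal T$. ∎

## 4. Proofs of Theorems A and B

*Proof of Theorem A.* The minimum of $\operatorname{OSpec}C$ is $1$ by [Or, Theorem 6]. Proposition 2.3 and Corollary 3.2 give every larger integer. ∎

For Theorem B, we show that a semiorthogonal complement can be generated at no extra cost.

**Proposition 4.1.** *Let $\mathcal K$ be an admissible subcategory of $\mathcal T$, with $\mathcal K=\langle K\rangle_{e+1}$. Suppose that $\mathcal K^\perp$ has a flexible pair. Then every $t\ge\max(3,e+2)$ belongs to $\operatorname{OSpec}\mathcal T$.*

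*Proof.* Let $\pi:\mathcal T\to\mathcal K^\perp$ and $\ell:\mathcal T\to\mathcal K$ be left adjoint to the inclusions. Both are exact, and $\pi\mathcal K=0$. Write $\eta:\mathrm{id}\to\ell$ for the unit. In $\mathcal K^\perp$, take $\mathcal G,\sigma,\tau$ from Proposition 3.1 and $G$ from the proof of Corollary 3.2.

Since $a\ge2$, there are triangles
$$A_2\to\operatorname{fib}\tau\to A_3\to,\qquad M_1\to A_2\to M_2\to,$$
with $M_1,M_2$ summands of $G$ lying in $\mathcal G$, and $A_3\in\langle G\rangle_{a-2}$. Here $\langle G\rangle_0=0$.

Put $\bar A=\operatorname{cone}(A_2\to A)$. Then $\tau$ factors through a map $\bar A\to P$ with fibre $A_3$. The proof of (5) therefore shows, for every standard $\varphi$, that
$$\operatorname{cone}(B^r\xrightarrow{\varphi}A^r\to\bar A^r)\in\langle G\rangle_{t-1}.\tag{6}$$

Define
$$G'=G\oplus K\oplus\ell B\oplus\operatorname{fib}(M_1\to A\to\ell A).$$
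Then $\pi G'\cong G\oplus M_1\in\mathcal G$. Since $\pi$ is essentially surjective, $\langle G'\rangle_t\neq\mathcal T$. It remains to show that every $Y\in\mathcal T$ lies in $\langle G'\rangle_{t+1}$.

After adding to $Y$ a summand from $\mathcal K^\perp$, we may assume that $Y'=\pi Y$ is the cone of a standard morphism $\varphi$. Now $Y$ is the fibre of a map $Y'\to Z$ with $Z\in\mathcal K$. This map factors through $\eta:Y'\to\ell Y'$. Put $Z'=\operatorname{fib}(\ell Y'\to Z)\in\mathcal K$. By (2),
$$Y\cong\operatorname{fib}(Y'\oplus Z'\to\ell Y').$$
Let $\mu$ be the composite $A_2^r\to A^r\to Y'$. By (1),
$$Y\in\operatorname{fib}(\eta\mu)*(\operatorname{cone}\mu\oplus Z').$$

By (2), $\operatorname{cone}\mu$ is the cone in (6). Since $e+1\le t-1$, the second factor lies in $\langle G'\rangle_{t-1}$.

For the first factor, note that $\eta\mu$ is the composite $A_2^r\to\ell A^r\to\ell Y'=\operatorname{cone}(\ell\varphi)$. So (2) and (1) give
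$$\operatorname{fib}(\eta\mu)\cong\operatorname{fib}(A_2^r\oplus\ell B^r\to\ell A^r)\in\operatorname{fib}(M_1\to\ell A)^r*(M_2\oplus\ell B)^r\subseteq\langle G'\rangle_2.$$
Hence $Y\in\langle G'\rangle_{t+1}$. ∎

*Proof of Theorem B.* By Beilinson [Be] and Kapranov [Ka], each of these varieties has a full exceptional collection divided into $d+1$ consecutive blocks of mutually orthogonal objects:

- on $\mathbb P^d$, the bundles $\mathcal O,\dots,\mathcal O(d)$;
- on a quadric, the bundles $\mathcal O,\dots,\mathcal O(d-1)$, followed by one block of twisted spinor bundles;
- on a Grassmannian, the Schur powers $\Sigma^\lambda\mathcal U^\vee$ of the dual tautological bundle, grouped by $|\lambda|$.

The sum of the collection has generation time at most $d$. By Rouquier's lower bound, $d$ is the minimum of the spectrum.

In each case the first two blocks form a strong exceptional pair whose Hom space has dimension $m\ge3$. They generate the derived category of the $m$-Kronecker quiver. The other $d-1$ blocks generate an admissible subcategory $\mathcal K=\langle K\rangle_{d-1}$. Propositions 2.2 and 4.1, with $e=d-2$, give every $t\ge\max(3,d)$. ∎

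**Remark.** Let $X$ be smooth and projective. By Proposition 4.1, $\operatorname{OSpec}X$ contains all large integers whenever $\mathbf D^b(X)$ has an admissible subcategory with a flexible pair. This applies, for example, to the blow-up of any smooth projective variety of dimension at least three along a smooth curve of genus at least two.

## 5. Proof of Theorem C

Hom-orthogonal objects with only scalar endomorphisms generate an abelian subcategory under extensions [Ri, 1.2]. De Jong used this to construct objects that fail to generate $\mathbf D^b(C)$ classically; see [Pi]. We use an asymptotic version of that argument.

Let $X$ be a projective variety of dimension at least two. Then $\mathbf D^b(X)$ has a generator of finite time [Ro], so every classical generator has finite time. Every coherent sheaf is the quotient of a vector bundle by a torsion-free sheaf. Every torsion-free sheaf is filtered by torsion-free sheaves of rank one. Hence there is a generator $L_1\oplus\dots\oplus L_m$ with each $L_i$ torsion-free of rank one.

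Choose distinct smooth points $p_1,\dots,p_m$ at which all the $L_i$ are locally free. Let $\mathfrak m_i$ be their ideal sheaves, and put $I=\prod\mathfrak m_i$. Define
$$P_{i,n}=\mathfrak m_i^nL_i,\qquad G_n=\bigoplus_i(P_{i,n}\oplus\mathcal O_{p_i}).$$
Each $G_n$ is a generator, since $L_i/P_{i,n}$ is an iterated extension of copies of $\mathcal O_{p_i}$. We show that their generation times are unbounded.

*Step 1: orthogonality.* For fixed $c$ and all large $n$,
$$\operatorname{Hom}(I^cP_{j,n},P_{i,n})=\begin{cases}k\cdot\text{inclusion}&i=j,\\0&i\ne j.\end{cases}\tag{7}$$
Indeed, since $\dim X\ge2$, such a map extends uniquely across the chosen points to a map $s:L_j\to L_i$. If $i=j$, then $s$ is a scalar, because $\operatorname{End}(L_i)$ is a finite-dimensional subalgebra of $k(X)$. If $i\ne j$, then $s$ vanishes to order at least $n-c$ at $p_i$. The nonzero elements of the finite-dimensional space $\operatorname{Hom}(L_j,L_i)$ have bounded order of vanishing there, so $s=0$ for large $n$.

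*Step 2: a limit category.* Start with the abelian category of sequences $(E_n)$ of coherent sheaves. Consider the Serre subcategory of sequences for which some fixed power $I^c$ annihilates almost all $E_n$. Let $\mathcal A$ be the quotient.

Let $\mathcal B\subseteq\mathcal A$ consist of the objects isomorphic to sequences $(\bigoplus_iV_{i,n}\otimes P_{i,n})_n$, with finite-dimensional vector spaces $V_{i,n}$. These sheaves are torsion-free. So a morphism in $\mathcal A$ between two such sequences is represented, for some $c$ and almost all $n$, by maps
$$\bigoplus_jV_{j,n}\otimes I^cP_{j,n}\to\bigoplus_iV'_{i,n}\otimes P_{i,n}.$$
By (7), it is induced by linear maps $V_{i,n}\to V'_{i,n}$. Thus $\mathcal B$ is closed under kernels and cokernels.

Let $\mathcal C$ consist of the objects of $\mathcal A$ having a finite filtration with factors in $\mathcal B$. It is closed under extensions. We check that it is closed under kernels and cokernels, and hence under summands.

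First let $f:B\to E$ with $B\in\mathcal B$ and $E\in\mathcal C$. Choose $0\to E'\to E\to B'\to0$, where $B'\in\mathcal B$ and $E'$ has a shorter filtration. Put $B_0=\ker(B\to B')\in\mathcal B$. Then $\ker f=\ker(B_0\to E')$, and there is an exact sequence
$$0\to\operatorname{coker}(B_0\to E')\to\operatorname{coker}f\to\operatorname{coker}(B\to B')\to0.$$
By induction, $\ker f\in\mathcal B$ and $\operatorname{coker}f\in\mathcal C$.

Now let $f:E_1\to E_2$ be any morphism in $\mathcal C$, and let $B\subseteq E_1$ be the first step of a filtration. The induced map $f':E_1/B\to E_2/f(B)$ is a morphism in $\mathcal C$ with the same cokernel as $f$. There is an exact sequence $0\to\ker(f|_B)\to\ker f\to\ker f'\to0$. Induction on the filtration length of $E_1$ finishes the check.

*Step 3: conclusion.* Write $\mathcal H(Y)$ for the direct sum of the cohomology sheaves of $Y$. We claim that if $N$ is fixed and $Y_n\in\langle G_n\rangle_N$ for all $n$, then $(\mathcal H(Y_n))_n\in\mathcal C$.

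For $N=1$ this holds because the skyscraper summands vanish in $\mathcal A$. The inductive step follows from the long exact cohomology sequence and the closure properties of Step 2.

Let $q$ be a closed point different from the $p_i$. The constant sequence $(\mathcal O_q)$ is nonzero in $\mathcal A$. Generic ranks of an object of $\mathcal A$ are well defined up to changing finitely many terms, and they are additive. Every nonzero object of $\mathcal C$ has positive generic rank for infinitely many $n$, so $(\mathcal O_q)\notin\mathcal C$. Therefore no $N$ satisfies $\mathcal O_q\in\langle G_n\rangle_N$ for all $n$. ∎

## 6. Proof of Theorem D

The argument is a uniform version of tensor nilpotence; compare the index of descendability in [BS, §11]. Blowing up and then using a derived splitting is also the strategy for the Briançon–Skoda theorem in [MMRS].

Let $X=\operatorname{Spec}S$ be smooth of dimension $d$. The lower bound is Rouquier's. For the upper bound we use two known results.

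- $\mathbf D^b(X)=\langle S\rangle_{d+1}$, since $S$ has global dimension $d$ [KK].
- If $S$ is a regular noetherian ring and $Y\to\operatorname{Spec}S$ is proper and surjective, then $S\to R\Gamma(Y,\mathcal O_Y)$ splits in the derived category [Bh, Theorem 1.2].

Represent a generator $G$ by a bounded complex of vector bundles with differential $\partial$. Some cohomology $H^i(G)$ is nonzero at the generic point, since otherwise $G$ would generate only torsion complexes.

The generic fibres of $\operatorname{im}\partial^{i-1}$ and $\ker\partial^i$ define a $k(X)$-point in a product of Grassmann bundles of $G^i$. Let $Y$ be its reduced closure. Then $f:Y\to X$ is projective and birational. There are subbundles $\mathcal B\subseteq\mathcal Z\subseteq f^*G^i$ with
$$\operatorname{im}(f^*\partial^{i-1})\subseteq\mathcal B,\qquad(f^*\partial^i)(\mathcal Z)=0,\qquad\operatorname{rk}(\mathcal Z/\mathcal B)>0.$$
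These conditions hold everywhere because they hold generically and $Y$ is integral.

On an affine open where $\mathcal Z/\mathcal B$ is free, this filtration splits, and $\mathcal O[-i]$ is a summand of $f^*G$. On such an open, the unit $\mathcal O\to f^*(G\otimes G^\vee)$ is a split monomorphism.

Since $Y$ is quasi-projective, every finite set of points lies in such an open. Choose these opens successively, each containing the generic points of what remains uncovered. Then $d+1$ of them cover $Y$.

Complete the unit to a triangle
$$E\xrightarrow{\ \xi\ }S\to G\otimes G^\vee\to.$$
The class $f^*\xi\in H^0(Y,f^*E^\vee)$ vanishes on each of the $d+1$ opens. It therefore lifts to cohomology with support in each complement. The complements have empty intersection, so taking the cup product gives $f^*\xi^{\otimes(d+1)}=0$. By adjunction and Bhatt's splitting, $\xi^{\otimes(d+1)}=0$.

Thus $S$ is a summand of $\operatorname{cone}(\xi^{\otimes(d+1)})$. This cone is an iterated extension of the $d+1$ objects $G\otimes G^\vee\otimes E^{\otimes j}$ for $0\le j\le d$. After tensoring, every object of $\mathbf D^b(X)$ is a summand of an iterated extension of $d+1$ objects of the form $G\otimes M$. Each $M$ lies in $\langle S\rangle_{d+1}$, so $G\otimes M\in\langle G\rangle_{d+1}$. Hence $\mathbf D^b(X)=\langle G\rangle_{(d+1)^2}$. ∎

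## References

[BFK] M. Ballard, D. Favero, L. Katzarkov, *Orlov spectra: bounds and gaps*, Invent. Math. 189 (2012), 359–430.

[Be] A. Beilinson, *Coherent sheaves on $\mathbb P^n$ and problems of linear algebra*, Funct. Anal. Appl. 12 (1978), 214–216.

[Bh] B. Bhatt, *On the direct summand conjecture and its derived variant*, Invent. Math. 212 (2018), 297–317.

[BS] B. Bhatt, P. Scholze, *Projectivity of the Witt vector affine Grassmannian*, Invent. Math. 209 (2017), 329–423.

[Ka] M. Kapranov, *On the derived categories of coherent sheaves on some homogeneous spaces*, Invent. Math. 92 (1988), 479–508.

[Kr] H. Krause, *Morphisms determined by objects in triangulated categories*, arXiv preprint, October 2011.

[KK] H. Krause, D. Kussin, *Rouquier's theorem on representation dimension*, Contemp. Math. 406 (2006), 95–103.

[MMRS] L. Ma, P. McDonald, Rebecca R.G., K. Schwede, *The Briançon–Skoda theorem for pseudo-rational and Du Bois singularities and uniformity in excellent rings*, preprint, 2025.

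[Or] D. Orlov, *Remarks on generators and dimensions of triangulated categories*, Mosc. Math. J. 9 (2009), 143–149. Numbering as in arXiv:0804.1163.

[Pi] D. Pirozhkov, *Generators vs. classical generators in derived categories of curves*, arXiv:2510.25558.

[Ri] C. M. Ringel, *Representations of $K$-species and bimodules*, J. Algebra 41 (1976), 269–302.

[Ro] R. Rouquier, *Dimensions of triangulated categories*, J. K-Theory 1 (2008), 193–256.

[Ta] R. Takahashi, *Uniformly dominant local rings and Orlov spectra of singularity categories*, arXiv:2412.00669.
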